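\documentclass[reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*),itemsep=3pt,topsep=3pt}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathbf{Y}}

\title{Weak amenability of mapping class groups}
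\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a connected, orientable surface of finite type. We show that the mapping class group $\Mod(S)$ is weakly amenable in the sense of Cowling and Haagerup. In particular, it has the approximation property of Haagerup and Kraus, and all braid groups are weakly amenable. The proof rests on the fact that the indicator function of a finite product of subsurface subgroups is a Herz--Schur multiplier. Together with known rigidity theorems, the result implies that if $S$ has complexity at least four, then every free, ergodic, probability measure preserving action of $\Mod(S)$ is virtually $W^*$-superrigid.
\end{abstract}

\maketitle

\section{Introduction}

Approximation properties of discrete groups are substitutes for Fej\'er summation of Fourier series. The subject goes back to Haagerup \cite{Ha79}, who found a summation method for free groups, although these are not amenable. Cowling and Haagerup \cite{CH89} later introduced the following notion. A countable group $G$ is \emph{weakly amenable} if there are finitely supported functions $\varphi_n$ on $G$ that converge pointwise to $1$ and satisfy
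\[ \sup_n \big\| (x,y)\mapsto \varphi_n(x^{-1}y) \big\| < \infty , \]
where the norm is the Schur multiplier norm. Equivalently, the reduced group $C^*$-algebra $C_r^*(G)$ has the completely bounded approximation property. Since the work of Ozawa and Popa \cite{OP10} and of Popa and Vaes \cite{PV14}, weak amenability has also been one of the main hypotheses in uniqueness theorems for Cartan subalgebras.

Hyperbolic groups are weakly amenable by a theorem of Ozawa \cite{Oz08}, and so are groups acting properly on finite-dimensional CAT(0) cube complexes \cite{GH10,Mi08}. Lattices in simple Lie groups of higher rank are not, and neither is $\Z^2\rtimes \mathrm{SL}_2(\Z)$ \cite{Ha16}. The last example shows that the property does not pass to extensions, unlike the weaker approximation property (AP) of Haagerup and Kraus \cite{HK94}.

Mapping class groups share features with both hyperbolic groups and higher rank lattices, and it has been an open problem on which side they fall. Kida \cite{Ki08} and Hamenst\"adt \cite{Ham09} proved that they are exact, and Bestvina, Bromberg and Fujiwara \cite{BBF15} proved that they have finite asymptotic dimension. These results provide approximating kernels on $G\times G$, but not kernels that are invariant under translation. Pure braid groups have the AP, being iterated extensions of free groups. To our knowledge, however, weak amenability was not known for braid groups in general, and even the AP was not known for closed surfaces of genus at least three. The problem gained further interest when Horbez, Huang and L\'ecureux \cite{HHL23} showed that mapping class groups are properly proximal. By a theorem of Boutonnet, Ioana and Peterson \cite{BIP21}, weak amenability was then the only missing ingredient for uniqueness of Cartan subalgebras.

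In this paper we solve the problem. Our main results are collected below.

\begin{thmx}[cf.\ Theorem \ref{thm:main}, Corollary \ref{cor:groups}, Corollary \ref{cor:cartan}]\label{thm:intro}
Let $S$ be a connected, orientable surface of genus $g$ with $p$ punctures.
\begin{enumerate}
\item The group $\Mod(S)$ is weakly amenable.
\item Mapping class groups of orientable surfaces of finite type with boundary are weakly amenable. In particular, so is every braid group.
\item Suppose that $3g-3+p\geq 4$, and let $\Mod(S)\curvearrowright X$ be a free, ergodic, probability measure preserving action. Then $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Mod(S)$ up to unitary conjugacy, and this factor determines the action up to virtual conjugacy.
\end{enumerate}
\end{thmx}

The conclusion of part (iii) was obtained by Chifan, Ioana and Kida \cite{CIK15} for central quotients of braid groups and for certain mapping class groups of low genus.

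We briefly describe the proof. The geometry of $\Mod(S)$ is governed by the projections to the curve graphs of subsurfaces \cite{MM00}, and we cut these projections off one orbit of subsurfaces at a time. The difficulty is that projections are only controlled up to bounded errors, and a bounded kernel need not be a Schur multiplier. We therefore replace them by quantities defined in terms of products of subgroups supported on subsurfaces. Theorem \ref{thm:tame} shows that for such a product $R$, the relation $x^{-1}y\in R$ is a finite union of relations of the form $\alpha(x)=\beta(y)$. This turns the errors into Schur multipliers. Their norms depend on the earlier cut-offs, and we remove this dependence by averaging over widely separated scales.

Several ideas come from earlier work. Our treatment of radial functions on a curve graph adapts Ozawa's argument for hyperbolic groups \cite{Oz08}. Local finiteness is replaced by Bowditch's theorem on tight geodesics \cite{Bo08}, as in \cite{BF08,Ki08}. An induction through coned-off versions of the group is used by Behrstock, Hagen and Sisto \cite{BHS17} to bound asymptotic dimension. Relations given by products of subsurface subgroups appear in the work of Disarlo, Koberda and de la Nuez Gonz\'alez on the model theory of the curve graph \cite{DKN20}.

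Section \ref{sec:prelim} recalls what we need about Schur multipliers and subsurface projections. In Section \ref{sec:results} we study products of subsurface subgroups, construct the cut-offs, and deduce Theorem \ref{thm:intro}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schur multipliers}

We refer to \cite[Section 12.3 and Appendix D]{BO08} for background. Weak amenability passes to subgroups, to finite direct products, and from a subgroup of finite index to the whole group.

For a kernel $k$ on a product of sets $X\times X'$, we denote by $\|k\|$ the infimum of $\sup_x\|\xi(x)\|\sup_y\|\eta(y)\|$ over all Hilbert space valued maps with $k(x,y)=\langle\xi(x),\eta(y)\rangle$. If $k$ is only defined on a subset of $X\times X'$, then $\|k\|\leq C$ means that it has an extension of norm at most $C$. We write $[P]$ for the indicator function of a condition $P$. A \emph{Schur set} is a subset of $X\times X'$ whose indicator function has finite norm. A \emph{block relation} is a set $\{(x,y):\alpha(x)=\beta(y)\}$, where $\alpha$ and $\beta$ are arbitrary maps.

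\begin{lemma}\label{lem:schur}
The following hold.
\begin{enumerate}
\item The norm is submultiplicative for the pointwise product, and it does not increase under a substitution $(x,y)\mapsto(\alpha(x),\beta(y))$.
\item For kernels $k_j$ and functions $u_j,v_j$, we have
\[ \Big\|\sum_j u_j(x)v_j(y)k_j(x,y)\Big\|\leq \sup_j\|k_j\|\,\sup_x\Big(\sum_j|u_j(x)|^2\Big)^{1/2}\sup_y\Big(\sum_j|v_j(y)|^2\Big)^{1/2}. \]
\item Block relations and product sets have norm at most $1$. A Boolean combination of finitely many Schur sets is a Schur set, with norm bounded in terms of their number and their norms.
\item For a function $\psi$ on $\Z$, the kernel $\psi(j-i)$ has norm at most $\|\psi\|_2$. It has norm $\psi(0)$ if $\psi$ is positive definite.
\end{enumerate}
\end{lemma}

These statements follow from the definition by taking tensor products, direct sums, basis vectors and translates of a vector, respectively.

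\subsection{Subsurface projections}

Until Theorem \ref{thm:main}, the surface $S$ has no boundary and has complexity $3g-3+p\geq2$. A \emph{domain} is the isotopy class of a connected essential subsurface which is not a pair of pants. This includes $S$ itself, and also annuli, to which we assign complexity $0$. We write $Z\sqsubseteq Y$ if $Z$ can be isotoped into $Y$. Note that with this convention, the annuli around the components of $\partial Y$ are nested in $Y$. If $Z\sqsubseteq Y$ and $Z\neq Y$, we write $Z\sqsubset Y$, and then $Z$ has smaller complexity than $Y$.

Every domain $Y$ has a curve graph $\CC(Y)$, which is hyperbolic \cite{MM99}. It is the Farey graph if $Y$ has complexity one. We denote its metric by $d$, and the distance between two subsets is the minimal distance. A curve \emph{cuts} $Y$ if it cannot be isotoped off $Y$, and it then has a projection $\pi_Y$ to $\CC(Y)$ \cite{MM00}. Two domains \emph{overlap} if each is cut by the boundary of the other. Domains that do not overlap are nested or disjoint. If $\partial V$ cuts $Z$, then either $V\sqsubset Z$ or the two overlap.

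We fix a finite set $\mu$ of curves that fills $S$, and put $\pi_Y(x)=\pi_Y(x\mu)$ for $x\in\Mod(S)$. If $a$ and $b$ are mapping classes or multicurves cutting $Y$, we set
\[ d_Y(a,b)=\diam(\pi_Y(a)\cup\pi_Y(b)). \]
These numbers are equivariant and satisfy the triangle inequality. Finally, let
\[ \LL_K(x,y)=\{Y: d_Y(x,y)>K\}, \]
and let $\MM_K(x,y)$ be the set of $\sqsubseteq$-maximal elements of $\LL_K(x,y)$.

\begin{proposition}\label{prop:proj}
For every sufficiently large constant $\theta$, the following hold for all $x,y\in\Mod(S)$.
\begin{enumerate}
\item For every finite set $\nu$ of curves, $\diam\pi_Y(\nu)$ is bounded independently of $Y$. It is at most $\theta$ if $\nu=x\mu$ or if $\nu$ is a multicurve.
\item If $Y$ and $Z$ overlap, then $\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\leq\theta$.
\item There is a strict partial order $\prec$ on $\LL_{3\theta}(x,y)$ in which two domains are comparable exactly when they overlap. If $V\prec W$, then $d_V(y,\partial W)\leq\theta$ and $d_W(x,\partial V)\leq\theta$. Interchanging $x$ and $y$ reverses the order.
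\item Let $V\sqsubset Z$, and suppose that $\partial V$ cuts $Z$. If all vertices of a geodesic in $\CC(Z)$ cut $V$, then its projection to $\CC(V)$ has diameter at most $\theta$. If $d_V(x,y)>3\theta$, then $d_Z(x,\partial V)\leq d_Z(x,y)+\theta$.
\item For each $K$, only finitely many $x$ satisfy $d_Z(1,x)\leq K$ for all $Z$. Only finitely many domains $V$ satisfy $d_Z(1,\partial V)\leq K$ for all $Z$ cut by $\partial V$.
\item For $K\geq3\theta$, the cardinality of $\MM_K(x,y)$ is bounded in terms of $K$.
\end{enumerate}
\end{proposition}

Parts (i) and (iv) are the Lipschitz and bounded geodesic image theorems of \cite{MM00}. Part (ii) is Behrstock's inequality \cite{Be06}, and (iii) is the resulting time order, see \cite[Section 4]{BKMM12}. Part (v) follows from the distance formula \cite{MM00} and its analogue for intersection numbers \cite{CR07}. Part (vi) is \cite[Lemma 2.5]{BHS19}.

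The next proposition is our substitute for local finiteness of curve graphs.

\begin{proposition}\label{prop:slice}
For every $r$ there is an integer $\ell(r)$ with the following property. Let $Y$ be a non-annular domain, and let $a,b\in\CC(Y)$ satisfy $d(a,b)\geq\ell(r)$. Then there is a set $P$ of at most $\ell(r)$ vertices such that any two vertices $a',b'$ with $d(a,a')\leq r$ and $d(b,b')\leq r$ are joined by a geodesic that meets $P$.
\end{proposition}

\begin{proof}
If $Y$ has complexity at least two, take the vertices near the midpoint of $a$ and $b$ that lie on tight geodesics between the two balls. Their number is bounded by \cite[Theorem 1.2]{Bo08}. In the Farey graph, consecutive edges separating $a$ from $b$ share a vertex. One of these edges is therefore disjoint from both balls, and we take its two endpoints.
\end{proof}

We call $P$ an \emph{$r$-slice} for $a,b$. After discarding superfluous vertices, it lies within distance $d(a,b)+3r$ of $a$.

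\subsection{Subsurface subgroups}

By \cite[Proposition 5.8]{BBF15}, there is a subgroup $G$ of finite index in $\Mod(S)$ such that any two distinct domains in the same $G$-orbit overlap. We fix such a subgroup. For a domain $U$, let $G_U$ consist of the elements of $G$ that are supported in $U$. Then $gG_Ug^{-1}=G_{gU}$ for $g\in G$, and $G_Z\subseteq G_U$ if $Z\sqsubseteq U$. If $U$ is an annulus, then $G_U$ is generated by a positive power $T_U$ of the Dehn twist, and its orbit maps are quasi-isometries from $\Z$ to $\CC(U)$, with uniform constants \cite{MM00}.

The following is the usual description of product regions, compare \cite[Section 2]{BM08}.

\begin{proposition}\label{prop:gate}
For every proper domain $U$, there are a constant $C_U$ and a map $p_U\colon G\to G_U$ such that the following hold, provided that $\theta$ is large enough.
\begin{enumerate}
\item If $Z\not\sqsubseteq U$ and $k\in G_U$, then $d_Z(1,k)\leq C_U$.
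\item If $Z\sqsubseteq U$ and $g\in G$, then $d_Z(p_U(g),g)\leq C_U$.
\item If $Z\not\sqsubseteq U$ is disjoint from $U$, then $d_Z(x,kx)\leq\theta$ for all $x\in G$ and $k\in G_U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Add to $\partial U$ finitely many curves that fill those components of $S\setminus U$ which have positive complexity. All these curves are fixed by $G_U$, and every $Z\not\sqsubseteq U$ is cut by one of them, say $\gamma$. Now (i) follows from $d_Z(1,k)\leq d_Z(1,\gamma)+d_{k^{-1}Z}(\gamma,1)$ and Proposition \ref{prop:proj}(i).

In (iii), the element $k$ acts trivially on $\CC(Z)$ unless $Z$ is an annulus. In that case it fixes all the curves $T_Z^j\gamma$, whose projections are coarsely dense in $\CC(Z)$.

For (ii), project the marking determined by $g\mu$ to $U$ as in \cite{Be06,BM08}, and use that $G_U$ acts cocompactly on the marking graph of $U$. This takes care of all $Z\sqsubseteq U$ except for the boundary annuli. These are corrected by boundary twists, which by (iii) have a bounded effect on the other projections.
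\end{proof}

\section{Results}\label{sec:results}

\subsection{Products of subsurface subgroups}

\begin{definition}
A \emph{template} is a subset of $G$ of the form $G_{U_1}\cdots G_{U_m}f$, where $m\geq0$, the $U_i$ are proper domains and $f\in G$. A finite union of templates is called \emph{tame}. A set $R\subseteq G$ is \emph{$K$-saturated} if, whenever $x^{-1}y\in R$ and $d_V(x,y)>K$, the domain $V$ is proper and $x^{-1}G_Vy\subseteq R$.
\end{definition}

Products of tame sets are tame, and the inverse of a $K$-saturated set is $K$-saturated. By equivariance, it suffices to check saturation for $x=1$.

\begin{lemma}\label{lem:sat}
The following hold.
\begin{enumerate}
\item Every tame set is $K$-saturated for some $K$.
\item If $R$ is $K$-saturated and $U$ is a proper domain, then $\{c:G_Uc\subseteq R\}$ and $\{c:cG_U\subseteq R\}$ are $(K+C_U)$-saturated.
\end{enumerate}
\end{lemma}

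\begin{proof}
For (i), it is enough to consider a template. Let $c=k_1\cdots k_mf$ with $k_i\in G_{U_i}$, and put $g_i=k_1\cdots k_i$. If $d_V(1,c)$ is large enough, then $V\sqsubseteq g_{i-1}U_i$ for some $i$ by Proposition \ref{prop:gate}(i). Hence $V$ is proper and $G_V\subseteq g_{i-1}G_{U_i}g_{i-1}^{-1}$. Multiplying $c$ on the left by an element of $G_V$ thus only changes the factor $k_i$.

For (ii), suppose that $G_Uc\subseteq R$ and $d_Z(1,c)>K+C_U$. Then $Z$ is proper, and we must show that $uG_Zc\subseteq R$ for $u\in G_U$. This is clear if $Z\sqsubseteq U$. Otherwise $d_{uZ}(1,uc)=d_Z(u^{-1},c)>K$, so that $uG_Zc=G_{uZ}uc\subseteq R$. The second set is treated by taking inverses.
\end{proof}

\begin{lemma}\label{lem:first}
For every $L\geq3\theta$ there is a finite set $\FF(L)$ of proper domains with the following property. Suppose that $d_S(x,y)\leq L$. If $V$ is $\prec$-minimal in $\MM_L(x,y)$, then $x^{-1}V\in\FF(L)$. If $V$ is $\prec$-maximal in $\MM_L(x,y)$, then $y^{-1}V\in\FF(L)$.
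\end{lemma}

\begin{proof}
By symmetry we may take $V$ to be $\prec$-minimal. By Proposition \ref{prop:proj}(v), it suffices to prove that $d_Z(x,\partial V)\leq L+\theta$ for every $Z$ cut by $\partial V$. If $V\sqsubset Z$, then $d_Z(x,y)\leq L$, and we apply Proposition \ref{prop:proj}(iv).

Suppose that $Z$ overlaps $V$ and that $d_Z(x,\partial V)>L+\theta$. Behrstock's inequality gives $d_V(x,\partial Z)\leq\theta$. Hence $d_V(y,\partial Z)>\theta$, and a second application gives $d_Z(y,\partial V)\leq\theta$. It follows that $d_Z(x,y)>L$, so $Z\sqsubseteq Z'$ for some $Z'\in\MM_L(x,y)$. Since $\partial V$ cuts $Z'$ and $V$ is $\sqsubseteq$-maximal, the domains $V$ and $Z'$ overlap. Thus $V\prec Z'$, and
\[ d_V(x,y)\leq d_V(x,\partial Z)+d_V(\partial Z,\partial Z')+d_V(\partial Z',y)\leq3\theta. \]
This contradicts $d_V(x,y)>L$.
\end{proof}

We can now prove the result on which the rest of the paper depends.

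\begin{theorem}\label{thm:tame}
Let $R\subseteq G$ be $K$-saturated.
\begin{enumerate}
\item The set $\{(x,y):x^{-1}y\in R\}$ is a finite union of block relations. In particular, it is a Schur set.
\item The set $R$ is a finite union of templates. These can be chosen so that each $c\in R$ lies in a template whose domains are $G$-translates of members of $\LL_K(1,c)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\nu\geq2$ be a bound for the number of pairwise disjoint distinct domains. Starting from $K_0=\max\{K,3\theta\}$, define
\[ L_i=K_i+\nu\theta,\qquad C_i=\max\{C_U:U\in\FF(L_i)\},\qquad K_{i+1}=K_i+C_i. \]
Let $x^{-1}y\in R$. We will move $x$ and $y$ towards the identity. More precisely, we construct $x_i,y_i\in G$ and $K_i$-saturated sets $R_i\subseteq R$ with $x_i^{-1}y_i\in R_i$, beginning with $x$, $y$ and $R$. Write $\LL_i=\LL_{L_i}(x_i,y_i)$ and $\MM_i=\MM_{L_i}(x_i,y_i)$. These sets do not contain $S$.

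\emph{The moves.} If no two members of $\MM_i$ overlap, we stop. Otherwise there are $V\prec W$ in $\MM_i$ such that $V$ is $\prec$-minimal and $W$ is $\prec$-maximal. By Behrstock's inequality, $d_V(1,\partial W)\leq\theta$ or $d_W(1,\partial V)\leq\theta$. Therefore
\[ d_V(y_i,1)\leq2\theta\qquad\text{or}\qquad d_W(x_i,1)\leq2\theta. \]
If the first inequality holds, we make a \emph{left move}. The domain $U=x_i^{-1}V$ lies in $\FF(L_i)$ by Lemma \ref{lem:first}, and we set
\[ x_{i+1}=x_i\,p_U(x_i^{-1}),\qquad y_{i+1}=y_i,\qquad R_{i+1}=\{c:G_Uc\subseteq R_i\}. \]
Otherwise we make a \emph{right move}. Here $U=y_i^{-1}W\in\FF(L_i)$, and
\[ x_{i+1}=x_i,\qquad y_{i+1}=y_i\,p_U(y_i^{-1}),\qquad R_{i+1}=\{c:cG_U\subseteq R_i\}. \]
In both cases $x_{i+1}^{-1}y_{i+1}\in R_{i+1}$ because $R_i$ is $K_i$-saturated, and $R_{i+1}$ is $K_{i+1}$-saturated by Lemma \ref{lem:sat}(ii).

\emph{The number of moves is bounded in terms of $K$.} After a left move, Proposition \ref{prop:gate} gives $d_Z(x_{i+1},x_i)\leq C_i$ for $Z\not\sqsubseteq V$, and $d_Z(x_{i+1},1)\leq C_i$ for $Z\sqsubseteq V$. In particular $d_V(x_{i+1},y_{i+1})\leq C_i+2\theta\leq L_{i+1}$. Hence
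\[ \LL_{i+1}\subseteq(\LL_i\setminus\{V\})\cup\{Z:Z\sqsubset V\}. \]
The same holds with $W$ in place of $V$ after a right move. Consequently $\MM_i\setminus\MM_{i+1}$ is nonempty, and every member of $\MM_{i+1}\setminus\MM_i$ is strictly nested in a member of $\MM_i\setminus\MM_{i+1}$. Let $v_i$ be the vector that counts the members of $\MM_i$ of each complexity, highest complexity first. These vectors decrease strictly in the lexicographic order. By Proposition \ref{prop:proj}(vi), $v_i$ belongs to a finite set depending only on $K$ and $i$. The lexicographic order is a well-order, so K\"onig's lemma gives a bound for the length of all such sequences.

\emph{The last stage.} Suppose that we stop at stage $i$, with $\MM_i=\{V_1,\dots,V_m\}$. These domains are pairwise disjoint, and none is nested in another. All of them are $\prec$-minimal, so $U_j=x_i^{-1}V_j\in\FF(L_i)$. The groups $G_{U_j}$ commute with each other, and hence $H=G_{U_1}\cdots G_{U_m}$ is a subgroup.

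Multiply $y_i$ on the left by elements of $G_{V_1},\dots,G_{V_m}$ in turn. When the turn comes to $V_j$, the distance to $x_i$ in $\CC(V_j)$ is still greater than $L_i-\nu\theta=K_i$, by Proposition \ref{prop:gate}(iii). Saturation therefore gives $Hx_i^{-1}y_i\subseteq R_i$.

Next, put $z_0=x_i$ and $z_j=z_{j-1}p_{U_j}(z_{j-1}^{-1}y_i)$. We have $z_{j-1}U_j=V_j$. By Proposition \ref{prop:gate}, $d_Z(z_m,y_i)\leq L_i+\nu C_i$ for every domain $Z$. Thus $f=z_m^{-1}y_i$ belongs to a finite set depending only on $K$ and $i$, and
\[ x_i^{-1}y_i\in Hf\subseteq R_i. \]

\emph{Conclusion.} Record the sequence of moves, each with its side and its domain $U$, together with $U_1,\dots,U_m$ and $f$. We have shown that only finitely many records occur. Fix one of them. Let $A$ be the product of the groups $G_U$ from the left moves, in the order in which they were made. Let $B$ be the product of those from the right moves, in the opposite order. The definition of the sets $R_i$ shows that $AHfB\subseteq R$.

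The formula for a left move only involves $x_i$ and $U$. The left moves of the record therefore define a map $\alpha\colon G\to G$ with $x^{-1}\alpha(x)\in A$ for all $x$. Similarly, the right moves define a map $\beta\colon G\to G$ with $\beta(y)^{-1}y\in B$ for all $y$. Consider the block relation
\[ \{(x,y):\alpha(x)H=\beta(y)f^{-1}H\}. \]
It contains every pair with the given record, and each of its pairs satisfies $x^{-1}y\in AHfB\subseteq R$. This proves (i), and shows that $R$ is the union of the templates $AHfB$.

For the last assertion, run the procedure on $(x,y)=(c^{-1},1)$. Then only left moves occur, and $\LL_{i+1}\subseteq\LL_i$. Hence all the domains $V$ and $V_j$ that are used belong to $\LL_K(c^{-1},1)=c^{-1}\LL_K(1,c)$.
\end{proof}

\begin{lemma}\label{lem:ball}
If $Y$ is a proper domain, then $\Stab_G(Y)$ is tame. If $Y$ is any non-annular domain, $p,q\in\CC(Y)$ and $t\geq0$, then the set
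\[ \Theta(p,q,t)=\{h\in\Stab_G(Y):d(p,hq)\leq t\} \]
is tame.
\end{lemma}

\begin{proof}
We show that both sets are saturated. If $h\in\Stab_G(Y)$ and $\partial Y$ cuts $V$, then $d_V(1,h)\leq d_V(1,\partial Y)+d_{h^{-1}V}(\partial Y,1)$ is uniformly bounded. If $\partial Y$ does not cut $V$, then $G_V\subseteq\Stab_G(Y)$. This proves the first claim.

Let $h\in\Theta(p,q,t)$, and let $d_V(1,h)$ be large. Then $V\neq Y$, and $\partial Y$ does not cut $V$. So $V$ is strictly nested in $Y$ or disjoint from it. By Proposition \ref{prop:proj}(i) and (iv), some vertex on a geodesic from $p$ to $hq$ does not cut $V$. Every $k\in G_V$ fixes this vertex, and therefore $d(p,khq)\leq t$.
\end{proof}

\subsection{Coned-off metrics}

\begin{convention}
Let $\YY_1=\{S\},\YY_2,\dots,\YY_N$ be the $G$-orbits of domains, listed by non-increasing complexity, and choose $Y_k\in\YY_k$. Fix a finite symmetric generating set $\Sigma$ of $G$. For $1\leq k\leq N+1$, let $\varrho_k$ be the left invariant word metric with respect to $\Sigma\cup\bigcup_{i\geq k}G_{Y_i}$. Thus $\varrho_1\leq1$, the metric $\varrho_{N+1}$ is proper, and the balls of $\varrho_k$ around $1$ are tame for $k\geq2$.

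From here through Proposition \ref{prop:orbit}, we fix $k\leq N$ and write $\YY=\YY_k$ and $\varrho=\varrho_k$. For $Y\in\YY$ we put $A_Y=\{g\in G:gY_k=Y\}$. Paths are taken in the Cayley graph that defines $\varrho$. A step from $g$ to $g'$ is a \emph{$Y$-step} if $g\in A_Y$ and $g^{-1}g'\in G_{Y_k}$. A step is a $Y$-step for at most one $Y$.
\end{convention}

A domain in $\YY_1\cup\dots\cup\YY_k$ cannot be strictly nested in a domain in $\YY_k\cup\dots\cup\YY_N$. By Propositions \ref{prop:proj}(i) and \ref{prop:gate}(i), there is therefore a constant $C_0$ such that
\begin{equation}\label{eq:step}
d_Y(x,y)\leq C_0(n+1)
\end{equation}
whenever $Y\in\YY$ and some path of length at most $n$ from $x$ to $y$ has no $Y$-step. The same bound holds for $Y\in\YY_1\cup\dots\cup\YY_{k-1}$ whenever $\varrho(x,y)\leq n$. We also take $C_0$ so large that $d_Z(z,\partial Y)\leq C_0$ for all $z\in A_Y$ and all $Z$ cut by $\partial Y$.

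\begin{lemma}\label{lem:next}
For all $n$ and $t$, the set of $c\in G$ such that $\varrho(1,c)\leq n$ and $d_Y(1,c)\leq t$ for all $Y\in\YY$ is bounded in the metric $\varrho_{k+1}$.
\end{lemma}

\begin{proof}
The set is contained in a tame set $R$, namely a $\varrho$-ball if $k\geq2$, and a set from Lemma \ref{lem:ball} if $k=1$. Choose $K\geq\max\{t,C_0(n+1)\}$ such that $R$ is $K$-saturated. By Theorem \ref{thm:tame}(ii), our set is covered by finitely many templates with domains in $\YY_{k+1}\cup\dots\cup\YY_N$. Each of these is $\varrho_{k+1}$-bounded.
\end{proof}

For the rest of this subsection, suppose that the domains in $\YY$ are not annuli. Fix a vertex $\gamma_0\in\CC(Y_k)$. For $Y\in\YY$, we define equivariant replacements for $\pi_Y$ and $d_Y$ by
\[ \Pi_Y(x)=\{z\gamma_0:z\in A_Y,\ \varrho(x,z)=\varrho(x,A_Y)\},\qquad \Delta_Y(x,y)=d(\Pi_Y(x),\Pi_Y(y)). \]
Fix an integer $m$, and let $X_Y=\{x\in G:\varrho(x,A_Y)\leq m\}$. A shortest path from $x$ to $A_Y$ has no $Y$-step. By \eqref{eq:step}, there is thus an integer $D$, depending on $m$, such that
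\begin{equation}\label{eq:D}
\diam(\Pi_Y(x)\cup\pi_Y(x))\leq D,\qquad |\Delta_Y(x,y)-d_Y(x,y)|\leq D
\end{equation}
for all $Y\in\YY$ and $x,y\in X_Y$.

\begin{lemma}\label{lem:close}
Let $t\geq0$.
\begin{enumerate}
\item The set $\{(p,q):d(p,q)\leq t\}\subseteq\CC(Y)\times\CC(Y)$ is a Schur set.
\item The set of pairs $((Y,p),y)$ with $Y\in\YY$, $p\in\CC(Y)$, $y\in X_Y$ and $d(p,\Pi_Y(y))\leq t$ is a Schur set.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Stab_G(Y_k)$ has finitely many orbits of vertices in $\CC(Y_k)$. For each $(Y,p)$ we may therefore choose $g\in A_Y$ such that $p_0=g^{-1}p$ lies in a fixed finite set, and we may treat each value of $p_0$ separately. If also $q=g'q_0$, then $d(p,q)\leq t$ means that $g^{-1}g'\in\Theta(p_0,q_0,t)$. So (i) follows from Lemma \ref{lem:ball} and Theorem \ref{thm:tame}.

If $k=1$, then $\Pi_S(y)=\{y\gamma_0\}$, and (ii) follows from (i). Let $k\geq2$. Denote by $B_i$ the $\varrho$-ball of radius $i$ around $1$, with $B_{-1}=\emptyset$. The condition in (ii) says that
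\[ g^{-1}y\in\bigcup_{i=0}^m\big(\Theta(p_0,\gamma_0,t)B_i\setminus\Stab_G(Y_k)B_{i-1}\big), \]
which is a Boolean combination of tame sets.
\end{proof}

\begin{lemma}\label{lem:offset}
For every $b$ there is $b'$ with the following property. Consider the triples $(x,Y,q)$ with $x\in X_Y$, $q\in\CC(Y)$ and $d(q,\Pi_Y(x))\geq b'$. For each integer $u$, the pairs $((x,Y,q),y)$ that satisfy
\[ y\in X_Y,\qquad d(q,\Pi_Y(y))\leq b,\qquad \Delta_Y(x,y)=d(q,\Pi_Y(x))+u \]
form a Schur set. It is empty if $|u|>b+D$.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{eq:D}. For each triple, fix a shortest geodesic from $q$ to $\Pi_Y(x)$. By hyperbolicity there is $r\geq b+D$, depending only on $b$ and $D$, such that this geodesic lies in the $r$-neighbourhood of every geodesic from $\Pi_Y(y)$ to $\Pi_Y(x)$ whenever $y\in X_Y$ and $d(q,\Pi_Y(y))\leq b$. Put $b'=\ell(r)$. Let $a$ be the vertex at distance $b'$ from $q$ on the fixed geodesic, and let $P$ be an $r$-slice for $q,a$. For all such $y$ we obtain
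\[ \Delta_Y(x,y)=\min_{p\in P}\big(d(p,\Pi_Y(x))+d(p,\Pi_Y(y))\big). \]
The set $P$ has bounded size, lies at bounded distance from $q$, and depends only on the triple. The numbers $d(p,\Pi_Y(x))-d(q,\Pi_Y(x))$ are therefore bounded and depend only on the triple. The numbers $d(p,\Pi_Y(y))$ are bounded as well. Hence our set is a finite Boolean combination of conditions on the triple and of pullbacks of the sets in Lemma \ref{lem:close}(ii).
\end{proof}

\subsection{Cutting off a single projection}

For $n\geq1$ and $Y\in\YY$, we write
\[ \Omega=\{(x,y):\varrho(x,y)\leq n\},\qquad \Omega_Y=\{(x,y)\in\Omega:\varrho(x,A_Y)\leq2n,\ \varrho(y,A_Y)\leq2n\}. \]
It is essential in the next proposition that $\kappa$ does not depend on $n$, and that $C$ does not depend on $s$.

\begin{proposition}\label{prop:single}
There is a constant $\kappa\geq1$, depending only on $G$, with the following property. Given $n$ and $K$, there is $C$ such that for every sufficiently large $s$, we can find $t>s$ and symmetric kernels $w_Y\colon\Omega_Y\to[0,1]$, $Y\in\YY$, which satisfy $w_{gY}(gx,gy)=w_Y(x,y)$ for $g\in G$, as well as the following.
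\begin{enumerate}
\item $w_Y(x,y)=1$ if $d_Y(x,y)\leq s$, and $w_Y(x,y)=0$ if $d_Y(x,y)\geq t$.
\item $\|w_Y\|\leq\kappa$ for all $Y\in\YY$.
\item The kernel $((x,Y),y)\mapsto w_Y(x,y)$, defined where $(x,y)\in\Omega_Y$ and $d_Y(y,1)\leq K$, has norm at most $C$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof for non-annular domains]
We use the previous subsection with $m=2n$, and we will take $w_Y=f\circ\Delta_Y$ for a suitable function $f$. All constants below are independent of $Y$.

Fix a vertex $o\in\pi_Y(1)$. For $x\in X_Y$, let $h(x)=d(o,\Pi_Y(x))$, and let $\sigma_x$ be a geodesic of length $h(x)$ from $o$ to a vertex $a_x\in\Pi_Y(x)$. Note that $d(\sigma_x(i),\Pi_Y(x))=h(x)-i$. For $j\in\Z$ and $x,y\in X_Y$, put
\[ \alpha_j(x)=2h(x)-j,\qquad E_j(x,y)=[\Delta_Y(x,y)\leq h(x)+h(y)-j]. \]
We make three claims.
\begin{enumerate}[label=(\alph*)]
\item $E_j=1$ for $j\leq0$. If $E_j(x,y)=1$, then $\alpha_j(x)\geq-D$ and $\alpha_j(y)\geq-D$.
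\item There are $\kappa_0\geq1$, independent of $n$, and $b_1$ such that $\|E_j\|\leq\kappa_0$ on the set where $\alpha_j(x)\geq b_1$ and $\alpha_j(y)\geq b_1$, for all $j$.
\item There are $C_1\geq\kappa_0$ and $b_2\geq b_1$ such that $\|E_j\|\leq C_1$ on the set where $\alpha_j(x)\geq b_2$ and $\alpha_j(y)<b_1$, for all $j$.
\end{enumerate}
Claim (a) holds because $|h(x)-h(y)|-D\leq\Delta_Y(x,y)\leq h(x)+h(y)$. For the other two we may assume that $j\geq1$, and we put $i=\lceil j/2\rceil$.

To prove (b), let $\delta\geq1$ be an integer such that geodesic triangles in $\CC(Y)$ are $\delta$-thin. Put $\ell=\max\{\ell(4\delta),100\delta\}$ and $b_1=8\ell+2D+1$. Let $P(x)$ consist of $\sigma_x(i+\ell)$ together with a $4\delta$-slice for $\sigma_x(i+2\ell),\sigma_x(i+3\ell)$. We show that $E_j(x,y)=1$ if and only if
\begin{equation}\label{eq:witness}
d(\Pi_Y(x),p)+d(p,q)+d(q,\Pi_Y(y))\leq h(x)+h(y)-j
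\end{equation}
for some $p\in P(x)$ and $q\in P(y)$. The condition is sufficient by the triangle inequality. If the Gromov product $(a_x|a_y)_o$ is at least $i+\ell$, then \eqref{eq:witness} holds for $p=\sigma_x(i+\ell)$ and $q=\sigma_y(i+\ell)$, since $d(p,q)\leq\delta$. Otherwise, a geodesic from $a_x$ to $a_y$ passes within $\delta$ of the four vertices
\[ \sigma_x(i+3\ell),\quad\sigma_x(i+2\ell),\quad\sigma_y(i+2\ell),\quad\sigma_y(i+3\ell) \]
in this order, at points that are at least $\ell$ apart and at least $D+\ell$ from its ends. By thinness of quadrilaterals, a shortest geodesic from $\Pi_Y(x)$ to $\Pi_Y(y)$ passes within $4\delta$ of these vertices, in the same order. It can therefore be rerouted through both slices, and the minimum of the left side of \eqref{eq:witness} equals $\Delta_Y(x,y)$. This proves the equivalence.

The set $P(x)$ has at most $\ell+1$ elements, all within $4\ell$ of $\sigma_x(i)$. So $d(\Pi_Y(x),p)=h(x)-i+u$ with $|u|\leq4\ell$, and likewise $d(q,\Pi_Y(y))=h(y)-i+v$ with $|v|\leq4\ell$. Now \eqref{eq:witness} reads $d(p,q)\leq2i-j-u-v$, and the right side is at most $8\ell+1$. By Lemmas \ref{lem:close}(i) and \ref{lem:schur}(iii), the norm of $E_j$ is bounded in terms of $\ell$ and $G$ alone. This proves (b).

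To prove (c), suppose that $E_j(x,y)=1$ and $\alpha_j(y)<b_1\leq\alpha_j(x)$. Then $(a_x|a_y)_o\geq j/2-D$ and $h(y)<(j+b_1)/2$. By thinness, $a_y$ lies within a distance $b$ of $q=\sigma_x(i)$, where $b$ depends only on $b_1$, $D$ and $\delta$. Apply Lemma \ref{lem:offset} with this $b$, and put $b_2=\max\{b_1,2b'+1\}$. On the set in (c), the support of $E_j$ is the union over $u$ of the sets from that lemma, each intersected with the condition $u\leq h(y)+i-j$ on $y$. This proves (c).

Let $M_0\geq\max\{b_2,s+D\}$ be an integer, and let $0<\lambda<1$. Put $c_M=(1-\lambda)\lambda^{M-M_0}$ for $M\geq M_0$, and $c_M=0$ for $M<M_0$. Consider the kernel
\[ F(x,y)=\sum_Mc_M[\Delta_Y(x,y)\leq M]=\sum_jc_{(\alpha_j(x)+\alpha_j(y))/2}\,E_j(x,y). \]
In the terms with $\alpha_j(x)\geq M_0$ and $\alpha_j(y)\geq M_0$, the coefficient is $u_j(x)u_j(y)$, where
\[ u_j(x)=(1-\lambda)^{1/2}\lambda^{(\alpha_j(x)-M_0)/2}\,[\alpha_j(x)\geq M_0]. \]
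Since $\sum_ju_j(x)^2=1$, these terms contribute at most $\kappa_0$ to the norm, by (b) and Lemma \ref{lem:schur}(ii). Next, fix an integer $\beta$ with $-D\leq\beta<M_0$, and consider the terms with $\alpha_j(y)=\beta$. Each $y$ occurs for exactly one $j$, and the coefficient vanishes unless $\alpha_j(x)>M_0$. So (b) or (c) applies, and these terms contribute at most $C_1(\sum_Mc_M^2)^{1/2}\leq C_1(1-\lambda)^{1/2}$. By symmetry and (a),
\[ \|F\|\leq\kappa_0+2(M_0+D)C_1(1-\lambda)^{1/2}. \]
Choose $\lambda$ so that the right side is less than $\kappa_0+1$.

For $M\geq M_0$, split $[\Delta_Y\leq M]$ according to the value of $\alpha_j(y)$, where $j=h(x)+h(y)-M$. By (a) there are at most $2M+2D+1$ pieces. Each is block diagonal with respect to $j$, and has norm at most $C_1$ by (b) and (c). The series over $M$ that defines $F$ therefore converges in norm, uniformly in $Y$. For large $M_1$, the function
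\[ f(v)=\Big(\sum_{M\leq M_1}c_M\Big)^{-1}\sum_{M\leq M_1}c_M[v\leq M] \]
thus satisfies $\|f\circ\Delta_Y\|\leq\kappa_0+1$. This gives (ii), and (i) holds with $t=M_1+D+1$.

In (iii) we have $d(o,\Pi_Y(y))\leq K+D$. Apply Lemma \ref{lem:offset} with $q=o$ and $b=K+D$. If $h(x)<b'$, then $w_Y(x,y)=1$ once $s$ is large. On the remaining pairs $(x,Y)$, the kernel is the sum over $|u|\leq b+D$ of $f(h(x)+u)$ times the indicator function of a Schur set that does not depend on $s$. As $0\leq f\leq1$, this gives (iii).
\end{proof}

\begin{proof}[Proof for annuli]
Here $k\geq2$. Write $T=T_Y$ and $K_1=C_0(n+1)$, and put
\[ J_Y(x,y)=\{j\in\Z:\varrho(T^jx,y)<\varrho(x,y)\}. \]
Suppose that $(x,y)\in\Omega$ and $d_Y(x,y)>K_1$. By \eqref{eq:step}, a shortest path from $x$ to $y$ has a $Y$-step. Replacing $x$ by $T^jx$ only changes the corresponding letter in the word for $x^{-1}y$, and one value of $j$ deletes this letter. Hence $\varrho(T^jx,y)\leq\varrho(x,y)$ for all $j$, and $J_Y(x,y)$ is nonempty. Moreover, $d_Y(T^jx,y)\leq K_1$ for $j\in J_Y(x,y)$. Otherwise the same argument applied to $(T^jx,y)$ would give $\varrho(x,y)\leq\varrho(T^jx,y)$.

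Choose integers $\tau_Y(x)$ such that $d_Y(T^{-\tau_Y(x)}x,1)$ is uniformly bounded. By the above, there is an integer $D$, depending on $n$, such that
\[ \emptyset\neq J_Y(x,y)\subseteq\tau_Y(y)-\tau_Y(x)+[-D,D] \]
whenever $(x,y)\in\Omega$ and $d_Y(x,y)>K_1$.

Let $\psi$ be the even function on $\Z$ that equals $1$ on $[0,M]$, is linear on $[M,2M]$ and vanishes from $2M$ on. Define $w_Y(x,y)$ to be the mean of $\psi$ over $J_Y(x,y)$ if $d_Y(x,y)>K_1$, and to be $1$ otherwise. These kernels are equivariant and symmetric. They satisfy (i) for some $t$ when $M$ is large in terms of $s$.

For a nonempty set $E$ of integers, let $\psi_E(v)$ be the mean of $\psi$ over $v+E$, and let $\psi_\emptyset=\psi$. For large $M$ we have $w_Y(x,y)=\psi_{E(x,y)}(\tau_Y(y)-\tau_Y(x))$ on all of $\Omega_Y$, where
\[ E(x,y)=\{u\in[-D,D]\cap\Z:\varrho(T^{u-\tau_Y(x)}x,T^{-\tau_Y(y)}y)<\varrho(x,y)\}. \]
Indeed, both sides equal $1$ if $d_Y(x,y)\leq K_1$. Balls of $\varrho$ are tame. By Theorem \ref{thm:tame}, the level sets of $E(x,y)$ in $\Omega$ are therefore Schur sets, with norms bounded independently of $Y$ and $M$. The function $\psi$ is the difference of two positive definite triangle functions of heights $2$ and $1$, and $\|\psi_E-\psi\|_2\to0$ as $M\to\infty$. By Lemma \ref{lem:schur}(iv), we get $\|w_Y\|\leq4$ for large $M$. This gives (ii).

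In (iii), the integers $\tau_Y(y)$ are bounded in terms of $K$. With a larger constant $D'$ in place of $D$, we then have $w_Y(x,y)=\psi_{E'}(-\tau_Y(x))$, where
\[ E'=\{u\in[-D',D']\cap\Z:\varrho(T_Y^{u-\tau_Y(x)}x,y)<\varrho(x,y)\}. \]
As a function of $((x,Y),y)$ with $(x,y)\in\Omega$, the set $E'$ takes finitely many values, and its level sets are Schur sets independent of $s$. For fixed $E'$, the number $\psi_{E'}(-\tau_Y(x))\in[0,1]$ depends only on $(x,Y)$. This gives (iii).
\end{proof}

\subsection{Cutting off an orbit of projections}

The product of the kernels $w_Y$ is invariant, but the obvious bound on its norm grows with $n$. An average of such products does better.

\begin{proposition}\label{prop:orbit}
Let $n\geq1$, and let $F\subseteq G$ be finite. There are $t$ and a $G$-invariant kernel $\Phi$ on $\Omega$ such that the following hold.
\begin{enumerate}
\item $\Phi(x,y)=1$ if $x^{-1}y\in F$, and $\Phi(x,y)=0$ if $d_Y(x,y)\geq t$ for some $Y\in\YY$.
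\item $\|\Phi\|\leq2\kappa+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $k=1$, we take $\Phi=w_S$ with $s$ large. Let $k\geq2$, and put $K=C_0(2n+2)+3\theta$. By \eqref{eq:step}, the following holds for distinct $Y,Z\in\YY$.
\begin{quote}
$(*)$\quad If $\varrho(x,A_Y)\leq2n$ and $d_Z(x,\partial Y)>K-\theta$, then every shortest path from $x$ to $A_Y$ has a $Z$-step. In particular, $\varrho(x,A_Z)\leq\varrho(x,A_Y)$.
\end{quote}
Let
\[ \NN(x)=\{Y\in\YY:\varrho(x,A_Y)\leq2n,\ d_Y(x,1)>K\}, \]
and let $\NN'(x)$ be the subset where $\varrho(x,A_Y)\leq n$. Distinct members of $\YY$ overlap, so $\NN(x)$ is totally ordered by the order $\prec$ of the pair $(x,1)$. If $Z\prec Y$ in $\NN(x)$, then $d_Z(1,\partial Y)\leq\theta$, and $(*)$ applies. Taking for $Y$ the last element, we find that
\begin{equation}\label{eq:list}
|\NN(x)|\leq2n+1.
\end{equation}

Choose $s_1\geq K$ large enough for Proposition \ref{prop:single}, and such that $d_Y(1,g)\leq s_1$ for all $g\in F$ and all $Y$. Given $s_j$, apply that proposition with $s=4s_j$ to obtain $t_j$ and kernels $w_Y^j$, and put $s_{j+1}=t_j+3s_j$. For $(x,y)\in\Omega$, define
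\[ \Phi_j(x,y)=\prod_{Y\in\YY,\ d_Y(x,y)>2K}w_Y^j(x,y). \]
By \eqref{eq:step}, there are at most $n$ factors, and each $Y$ that occurs satisfies $\varrho(x,A_Y)\leq n$ and $\varrho(y,A_Y)\leq n$. The kernel $\Phi=J^{-1}(\Phi_1+\dots+\Phi_J)$ is invariant and satisfies (i) with $t=t_J$. We show that it satisfies (ii) for large $J$.

\emph{A bound independent of $j$.} Every $Y$ in the product lies in $\NN'(x)\cup\NN'(y)$. Hence
\[ \Phi_j(x,y)=\prod_{Y\in\NN'(x)}w_Y^j(x,y)\prod_{Y\in\NN'(y)\setminus\NN'(x)}w_Y^j(x,y). \]
Consider the factor that belongs to the $i$-th member $Y$ of $\NN'(x)$, interpreted as $1$ if there is no such member. By \eqref{eq:list}, the condition $Y\in\NN(y)$ defines a disjoint union of at most $2n+1$ block relations. On each of them the factor is block diagonal with respect to $Y$, and has norm at most $\kappa$. Where the condition fails, we have $d_Y(y,1)\leq K$, and Proposition \ref{prop:single}(iii) applies. The second product is treated in the same way, the condition $Y\notin\NN'(x)$ being a Boolean combination of block relations. Thus $\|\Phi_j\|\leq C'$, where $C'$ depends on $n$ but not on $j$.

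\emph{Good points.} Call $x$ \emph{$j$-good} if no $Y\in\NN(x)$ satisfies $s_j<d_Y(x,1)\leq s_{j+1}$. By \eqref{eq:list}, a given $x$ fails to be $j$-good for at most $2n+1$ values of $j$.

Fix $j$. Let $Y(x)$ be the first $Y\in\NN(x)$ with $d_Y(x,1)>s_j$, if there is one. With $Y=Y(x)$, we claim that
\begin{equation}\label{eq:first}
d_Z(x,\partial Y)\leq2s_j\qquad\text{for all }Z\in\YY\setminus\{Y\}.
\end{equation}
If not, then $\varrho(x,A_Z)\leq2n$ by $(*)$, and $d_Y(x,\partial Z)\leq\theta$ by Behrstock's inequality. Thus $d_Y(1,\partial Z)>\theta$, and so $d_Z(1,\partial Y)\leq\theta$. It follows that $d_Z(x,1)>s_j$ and $Z\prec Y$, contrary to the choice of $Y$.

Let $Q$ be the set of $x$ for which $Y(x)$ is undefined or $\varrho(x,A_{Y(x)})>n$. By $(*)$, if $x\in Q$ and $\varrho(x,A_Y)\leq n$, then $d_Y(x,1)\leq s_j$. Consequently $\Phi_j(x,y)=1$ if $(x,y)\in\Omega$ and $x,y\in Q$.

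Now let $(x,y)\in\Omega$, where $x$ and $y$ are $j$-good and $x\notin Q$. Put $Y=Y(x)$, and note that $\varrho(y,A_Y)\leq2n$. There are three cases.
\begin{enumerate}[label=(\alph*)]
\item $Y(y)=Y$. Then \eqref{eq:first} gives $d_Z(x,y)\leq4s_j$ for all $Z\in\YY\setminus\{Y\}$, so $\Phi_j(x,y)=w_Y^j(x,y)$.
\item $d_Y(y,1)\leq s_j$. Then $d_Y(x,y)>s_{j+1}-s_j>t_j$, so $\Phi_j(x,y)=0$.
\item $d_Y(y,1)>s_j$ and $Z=Y(y)\neq Y$. Then $Z\prec Y$ for the pair $(y,1)$, so $d_Z(1,\partial Y)\leq\theta$. By \eqref{eq:first}, we get $d_Z(x,y)>s_{j+1}-\theta-2s_j\geq t_j$, and again $\Phi_j(x,y)=0$.
\end{enumerate}
The case $y\notin Q$ is symmetric. Extend each $w_Y^j$ to $G\times G$ with norm at most $\kappa$, and put
\[ B(x,y)=\sum_{Y\in\YY}[Y(x)=Y]\,[Y(y)=Y]\,w_Y^j(x,y). \]
Then $\|B\|\leq\kappa$ by Lemma \ref{lem:schur}(ii). We have shown that on pairs in $\Omega$ of $j$-good points, $\Phi_j$ agrees with the kernel
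\[ \Psi_j=1_{Q\times Q}+(1-1_{Q\times Q})B, \]
which has norm at most $2\kappa+1$.

\emph{Averaging.} Let $\chi_j$ be the indicator function of the $j$-good points, and extend $\Phi_j$ to $G\times G$ with norm at most $C'$. On $\Omega$ we have
\[ \Phi_j=\chi_j(x)\chi_j(y)\Psi_j+(1-\chi_j(x))\Phi_j+\chi_j(x)(1-\chi_j(y))\Phi_j. \]
Since $\sum_j(1-\chi_j(x))\leq2n+1$ for every $x$, Lemma \ref{lem:schur}(ii) gives
\[ \|\Phi\|\leq2\kappa+1+2C'\Big(\frac{2n+1}{J}\Big)^{1/2}. \]
This is at most $2\kappa+2$ for large $J$.
\end{proof}

\subsection{Weak amenability and applications}

It remains to multiply the cut-offs together.

\begin{theorem}\label{thm:main}
Let $S$ be a connected, orientable surface of finite type without boundary. Then $\Mod(S)$ is weakly amenable. In particular, it has the AP, and $C_r^*(\Mod(S))$ has the completely bounded approximation property.
\end{theorem}

\begin{proof}
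If $3g-3+p\leq1$, then $\Mod(S)$ is finite or virtually free, and the result is known. Otherwise it suffices to treat $G$. Let $F\subseteq G$ be finite. For $k=0,\dots,N$, we construct a function $\varphi_k$ on $G$ that equals $1$ on $F$, has $\varrho_{k+1}$-bounded support, and satisfies
\[ \|(x,y)\mapsto\varphi_k(x^{-1}y)\|\leq(2\kappa+2)^k. \]
Take $\varphi_0=1$. Given $\varphi_{k-1}$, choose $n\geq1$ such that its support lies in the $\varrho_k$-ball of radius $n$ around $1$. Let $\Phi$ be given by Proposition \ref{prop:orbit}. Put $\varphi_k(g)=\varphi_{k-1}(g)\Phi(1,g)$ on this ball, and $\varphi_k=0$ elsewhere. The kernel of $\varphi_k$ is the product of the kernel of $\varphi_{k-1}$ with any extension of $\Phi$, which gives the norm bound. The support of $\varphi_k$ is $\varrho_{k+1}$-bounded by Lemma \ref{lem:next}.

Since $\varrho_{N+1}$ is proper, $\varphi_N$ has finite support. The bound $(2\kappa+2)^N$ does not depend on $F$, so $G$ is weakly amenable.
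\end{proof}

\begin{corollary}\label{cor:groups}
The following groups are weakly amenable.
\begin{enumerate}
\item The mapping class group of a connected, orientable surface of finite type with boundary, and in particular every braid group.
\item Every extension $1\to\pi_1(S)\to E\to Q\to1$, where $S$ is a closed orientable surface of genus at least two and $Q$ is weakly amenable.
\end{enumerate}
\end{corollary}

\begin{proof}
Gluing a one-holed torus to each boundary component embeds a group as in (i) into the mapping class group of a surface without boundary \cite[Theorem 3.18]{FM12}. In (ii), the group $\pi_1(S)$ has trivial centre, so $E$ embeds in $\Aut(\pi_1(S))\times Q$. The first factor contains the mapping class group of the once-punctured surface with index two \cite[Chapter 8]{FM12}.
\end{proof}

Recall that two actions are \emph{virtually conjugate} if they become conjugate after passing to subgroups of finite index, restricting to an ergodic component, and dividing by finite normal subgroups.

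\begin{corollary}\label{cor:cartan}
Let $S$ be as in Theorem \ref{thm:main}, with $3g-3+p\geq4$. Let $\Mod(S)\curvearrowright X$ be a free, ergodic, probability measure preserving action, and put $M=L^\infty(X)\rtimes\Mod(S)$.
\begin{enumerate}
\item Every Cartan subalgebra of $M$ is unitarily conjugate to $L^\infty(X)$.
\item If $\Lambda\curvearrowright X'$ is a free, ergodic, probability measure preserving action of a countable group and $L^\infty(X')\rtimes\Lambda\cong M$, then the two actions are virtually conjugate.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\Mod(S)$ is properly proximal \cite{HHL23}. By \cite[Theorem 1.5]{BIP21}, conclusion (i) holds for every such action of a group that is both properly proximal and weakly amenable. In (ii), we may therefore assume that the isomorphism maps $L^\infty(X')$ onto $L^\infty(X)$, so that the actions are orbit equivalent. Kida's orbit equivalence rigidity theorem \cite{Ki08b} states that they are then virtually conjugate.
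\end{proof}

\end{document}
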